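\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\W{\mathcal W}
\def\J{\mathcal J}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\Om{\Omega}
\def\om{\omega}
\def\lc{\lesssim}
\def\la{\lessapprox}
\def\dist{\operatorname{dist}}
\def\inn#1#2{\langle#1,#2\rangle}

\begin{document}
\title[Rough singular integrals below $L\log L$]{Weak $(1,1)$ estimates for maximal truncated rough singular integrals below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 42B20; Secondary 42B25}
\keywords{Maximal truncation, rough kernel, odd kernel, weak $(1,1)$}

\begin{abstract}
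Lai proved that the maximal truncated rough singular integral is of weak type $(1,1)$ when $\Omega\in L\log L$. We show that in the plane the odd part of $\Omega$ need only belong to $L(\log L)^\alpha$ for some $\alpha>1/3$. The same condition suffices for the rough maximal operator, for which the best exponent known was $1/2$. We also show that in dimension $d\ge8$ a positive power of the logarithm is necessary, even for odd kernels.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. Consider a function $\Om\in L^1(S^{d-1})$, extended to $\R^d\setminus\{0\}$ so as to be constant on rays, such that
\begin{equation}\label{e:canc}
\int_{S^{d-1}}\Om\,d\sigma=0.
\end{equation}
The associated maximal truncated singular integral and maximal operator are
\[
T_{\Om,*}f(x)=\sup_{\epsilon>0}\Big|\int_{|y|>\epsilon}\frac{\Om(y)}{|y|^d}f(x-y)\,dy\Big|,\quad
M_\Om f(x)=\sup_{r>0}\frac1{r^d}\int_{|y|<r}|\Om(y)f(x-y)|\,dy.
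\]
Calder\'on and Zygmund \cite{CZ} proved that $T_{\Om,*}$ is bounded on $L^p$, $1<p<\infty$, if the even part of $\Om$ lies in $L\log L$. The odd part need only be integrable. Lai \cite{Lai} proved the weak type $(1,1)$ inequality when both parts lie in $L\log L$.

For the even part, $L\log L$ cannot be replaced by $L(\log L)^\alpha$ with $\alpha<1$, by an example of Weiss and Zygmund \cite{WZ}. Whether this can be done for the odd part has been open; see Zheng and Jiang \cite[Question (2)]{ZJ}. Our main result says that it can be done in the plane.

\begin{theorem}\label{t:main}
Let $d=2$ and $\alpha>1/3$. Suppose that $\Om$ satisfies \eqref{e:canc}, that its odd part is in $L(\log L)^\alpha(S^1)$ and that its even part is in $L\log L(S^1)$. Then for all $f\in L^1(\R^2)$ and $\lambda>0$,
\[
\lambda\,|\{x\in\R^2:T_{\Om,*}f(x)>\lambda\}|\le C_{\Om}\|f\|_1.
\]
The operator $M_\Om$ obeys the same inequality for every $\Om\in L(\log L)^\alpha(S^1)$.
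\end{theorem}

The known counterexamples with odd kernels only exclude powers of $\log\log L$, so one might expect every $\alpha>0$ to be admissible in every dimension. This is false.

\begin{theorem}\label{t:counter}
Let $q\ge3$ be an integer, $d\ge2^q$ and $0<\alpha<\frac14-\frac1{2q}$. There is an odd $\Om\in L(\log L)^\alpha(S^{d-1})$ such that $T_{\Om,*}$ is not of weak type $(1,1)$.
\end{theorem}

We do not determine the optimal exponents. The range $0<\alpha\le1/3$ remains open in the plane, and for $d\ge3$ we prove no positive result below $L\log L$.

The endpoint theory of rough operators goes back to Christ \cite{Chr}, Christ and Rubio de Francia \cite{CR} and Hofmann \cite{Hof}. For $\Om\in L\log L$ and all $d$, weak type $(1,1)$ was proved for $M_\Om$ in \cite{CR} and for the principal value operator by Seeger \cite{See}. Bhojak and Shrivastava \cite{BS} extended Lai's theorem to variation and jump operators under the same hypothesis. Some condition beyond integrability is needed: see Chen, Ji and Wang \cite{CJW} for $M_\Om$, and Lai and Mi \cite{LM} for singular integrals. Using a kernel due to Sun, Zheng and Jiang \cite{ZJ} showed that $T_{\Om,*}$ and $M_\Om$ can fail to be of weak type $(1,1)$ for odd $\Om\in L(\log\log L)^\beta$, $\beta<1$. The closest positive result is in \cite{CJW}, where $M_\Om$ is shown to be of weak type $(1,1)$ for $\Om\in L(\log L)^{1/2}(S^1)$.

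To describe the proof of Theorem \ref{t:main}, suppose that $\|\Om\|_1\le1$ and $\|\Om\|_\infty\le2^N$. In \cite{See,Lai} about $N$ scales are estimated one at a time in $L^1$. We treat only $O(J)$ scales in this way, and choose them separately for each pair consisting of a point and a direction. What remains is essentially a sum over $N/J$ frequency windows. We stop the mass of $f$ by a rule in which all directions share one exceptional set, and this lets us add the windows by the Cauchy--Schwarz inequality. The total cost is $J+(N/J)^{1/2}$, which is about $N^{1/3}$ for the best $J$.

The stopping rule is a discrete, many-directional relative of the partial balayage used by Ouyang, Spector and Stockdale \cite{OSS}. The windows are summed by means of the single annulus theorem of Lacey and Li \cite{LL}, in the form given in \cite{BDPR}, and an entropy inequality. The latter plays the role that the Chang--Wilson--Wolff inequality has in Demeter's work \cite{Dem}. We also use the orthogonality of sectors from \cite{See}, a kernel estimate of the kind found in \cite{CR}, and the linearization from \cite{Lai}.

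\subsection*{Outline of the paper}
Section \ref{s:2} reduces Theorem \ref{t:main} to Propositions \ref{p:local} and \ref{p:crude}. In Section \ref{s:3} these are derived from Lemmas \ref{l:between} and \ref{l:window}, which are proved in Section \ref{s:4}. Section \ref{s:5} contains the proof of Theorem \ref{t:counter} and can be read independently.

\subsection*{Notation}
We write $A\lc B$ if $A\le CB$, where $C$ depends only on fixed auxiliary functions and, in Section \ref{s:5}, on $d$. We write $A\la B$ if $A\le C(\log N)^CB$. The quasi-norm of weak $L^p$ is $\|\cdot\|_{p,\infty}$, and $\inn FG=\int FG$. For a cube or interval $Q$, $l(Q)$ is its sidelength and $aQ$ its concentric dilate; $c_I$ is the center of an interval $I$. The uncentered Hardy--Littlewood maximal operator is $M$, and $M_2$ is its one-dimensional version acting in the variable $x_2$. We put $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and call the support of $\hat f$ the spectrum of $f$. For a function on $\R$ denoted by a Greek letter, say $\kappa$, we put $\kappa^{(t)}(r)=t^{-1}\kappa(r/t)$ and $\kappa_j=\kappa^{(2^j)}$. We read $\kappa^{(0)}$ as $(\int\kappa)\delta_0$. Finally, $\nu=\frac12\chi_{[-1,1]}$ and $\gamma(r)=(1+|r|)^{-2}$.

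\section{Proof of Theorem \ref{t:main}: reduction to finitely many scales}\label{s:2}

\subsection{A reduction}
We shall prove the following quantitative statement.

\begin{theorem}\label{t:quant}
Let $N\ge10$ be an integer and let $\Om$ be an odd function on $S^1$ with $\|\Om\|_1\le1$ and $\|\Om\|_\infty\le2^N$. Then
\[
\|T_{\Om,*}f\|_{1,\infty}+\|M_\Om f\|_{1,\infty}\la N^{1/3}\|f\|_1.
\]
\end{theorem}

To deduce Theorem \ref{t:main} we may assume that $\Om$ is odd. Indeed, the even part is covered by \cite[Theorem 1.1]{Lai}, and $|\Om(x)|+|\Om(-x)|$ is the modulus of an odd function. Write $\Om=\sum_{n\ge0}\Om_n$, where $\Om_n$, $n\ge1$, is the part with $2^{n-1}<\log_2|\Om|\le2^n$. Then $\|\Om_n\|_1\le C_\Om2^{-\alpha n}$. By Theorem \ref{t:quant}, applied to $2^{\alpha n}\Om_n/C_\Om$, the operators associated with $\Om_n$ have weak type constants $O((n+1)^C2^{-(\alpha-1/3)n})$. Using these bounds at the levels $\lambda/(2(n+1)^2)$ and summing gives Theorem \ref{t:main}.

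\subsection{Dyadic decomposition}
Fix $\Om$ as in Theorem \ref{t:quant}. By splitting and symmetry we may assume that $\Om$ and $f$ are real and that $\Om$ vanishes unless $0\le x_2/x_1<1$. For $\theta\in\R$ put $v_\theta=(1,\theta)$ and $\om(\theta)=\Om(v_\theta)|v_\theta|^{-2}$. Then $\om$ is supported in $[0,1)$, $\|\om\|_1\le1$ and $\|\om\|_\infty\le2^N$.

Our operators will act on functions $g(y,\theta)$ of a point and a slope; a function on $\R^2$ is regarded as independent of $\theta$. For a kernel $k$ on $\R$ let
\[
k*_\theta g(x)=\int k(r)g(x-rv_\theta,\theta)\,dr,\qquad \T[k]g=\int\om(\theta)\,k*_\theta g\,d\theta.
\]
Define $\T^+[k]$ in the same way with $|\om|$ in place of $\om$. With $d\mu=|\om(\theta)|\,dy\,d\theta$ we have $\|\T^+[k]g\|_1\le\|k\|_1\|g\|_{L^1(\mu)}$.

Take a smooth radial $\varphi\ge0$ supported in $\{2^{-4}<|x|<2^{-2}\}$ with $\sum_j\varphi(2^{-j}x)=1$ for $x\ne0$. Let $T_j$ be convolution with $\mathcal K_j(x)=\varphi(2^{-j}x)\Om(x)|x|^{-2}$. Since $\Om$ is odd,
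\[
T_jg=\int\om(\theta)\,k_{j,\theta}*_\theta g\,d\theta,\qquad k_{j,\theta}(r)=\varphi(2^{-j}rv_\theta)/r.
\]
This formula also defines $T_jg$ when $g$ depends on $\theta$. Let $T_j^+$ be the operator obtained with $|\om|$ and $|k_{j,\theta}|$. We have $M_\Om f\lc\sup_jT_j^+|f|$ and $T_{\Om,*}f\lc M_\Om f+\sup_l|\sum_{j\ge l}T_jf|$, so it suffices to estimate these two suprema.

Let $L=C_0N$, where $C_0\ge9$ is a large absolute integer. The first proposition below is the main estimate of the paper.

\begin{proposition}\label{p:local}
Let $\J$ be a set of at most $2L$ consecutive integers and let $\tau:\R^2\times[0,1)\to\Z\cup\{-\infty\}$ be measurable. Then
\[
\Big\|\max_{l}\Big|\sum_{j\in\J,\,j\ge l}T_j(f\chi_{\{\tau<j\}})\Big|\Big\|_{1,\infty}+\Big\|\max_{j\in\J}T_j^+|f|\Big\|_{1,\infty}\la N^{1/3}\|f\|_1.
\]
\end{proposition}

\begin{proposition}\label{p:crude}
Let $0\le f\in L^1(\R^2)$ and $\Lambda>0$. There are a function $\tau$ as above and a set $E$ with $|E|\lc N\Lambda^{-1}\|f\|_1$ such that, for every $j\in\Z$,
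\[
T_j^+(f\chi_{\{\tau\ge j\}})=0\ \text{ outside }E,\qquad\|T_j^+(f\chi_{\{\tau<j\}})\|_2^2\lc N^2\Lambda\|f\|_1.
\]
\end{proposition}

Both are proved in Section \ref{s:3}. We now use them to prove Theorem \ref{t:quant}.

\subsection{Calder\'on--Zygmund decomposition}
Decompose $f=h+\sum_{Q\in\mathcal Q}b_Q$ at height $\lambda$. The dyadic squares $Q\in\mathcal Q$ are disjoint, $\sum|Q|\le\|f\|_1/\lambda$ and $\|h\|_2^2\lc\lambda\|f\|_1$. Each $b_Q$ is supported in $Q$, has mean zero and satisfies $\|b_Q\|_1\lc\lambda|Q|$. By the method of rotations, both maximal operators have norm $O(1)$ on $L^2$. This disposes of $h$.

Scales far above $l(Q)$ are handled by the following result of Lai.

\begin{lemma}[{\cite[Proposition 2.3]{Lai}}]\label{l:lai}
There are absolute constants $\delta,s_0>0$ with the following property. Let $T_j$ be defined by any bounded $\Om$ satisfying \eqref{e:canc}. For every $\mathcal Q'\subseteq\mathcal Q$ and $s\ge s_0$,
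\[
\Big\|\sup_l\Big|\sum_{j\ge l}\ \sum_{Q\in\mathcal Q',\,l(Q)=2^{j-s}}T_jb_Q\Big|\Big\|_2^2\lc2^{-\delta s}\|\Om\|_\infty^2\lambda\|f\|_1.
\]
\end{lemma}

To obtain this form, apply the cited proposition to the restriction of $f$ to $\bigcup_{Q\in\mathcal Q'}Q$, whose Calder\'on--Zygmund squares are those of $\mathcal Q'$. Use the two kernels $2\operatorname{sgn}x_1$ and $\Om/\|\Om\|_\infty+2\operatorname{sgn}x_1$, whose $L^1$ and $L^\infty$ norms are comparable to $1$.

\subsection{Estimates related to bad functions}
For $n\in\Z$ put
\[
b^n=\sum_{2^{nL}\le l(Q)<2^{(n+1)L}}b_Q,\qquad\J_n=\Z\cap[nL,(n+2)L).
\]
If $j<nL$, then $T_jb^n$ and $T_j^+b^n$ vanish outside $\bigcup3Q$. The terms with $j\ge(n+2)L$ have $s=j-\log_2l(Q)>L$, and for fixed $s$ they correspond to a subfamily of $\mathcal Q$. If $C_0$ is large, then $\sum_{s>L}2^{N-\delta s/2}\lc1$, so by Lemma \ref{l:lai} their total contribution has squared $L^2$ norm $O(\lambda\|f\|_1)$. For $T_j^+$ we first subtract from $|\Om|$ its mean, whose contribution is at most $CM(f-h)$.

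We are left with $j\in\J_n$. Each $j$ lies in two of the sets $\J_n$, and Proposition \ref{p:local} gives
\[
\sum_n\big|\big\{\max_{j\in\J_n}T_j^+|b^n|>\lambda\big\}\big|\la N^{1/3}\|f\|_1/\lambda.
\]
This proves the bound for $M_\Om$.

For the singular integral we treat even and odd $n$ separately, so that $j$ determines $n$. Apply Proposition \ref{p:crude} to $|b^n|$ with $\Lambda=N^{-6}\lambda$, obtaining $\tau_n$ and $E_n$. For $j\in\J_n$ put
\[
w_j=T_j(b^n\chi_{\{\tau_n<j\}}),\qquad G_n=\max_l\Big|\sum_{j\in\J_n,\,j\ge l}(T_jb^n-w_j)\Big|.
\]
Then $G_n$ vanishes outside $E_n$, and $|E_n|\lc N^7\|b^n\|_1/\lambda$. Two applications of Proposition \ref{p:local} give $\|G_n\|_{1,\infty}\la N^{1/3}\|b^n\|_1$. Hence
\[
\int\min(G_n,\lambda)\le N^{-7}\lambda|E_n|+\int_{N^{-7}\lambda}^\lambda|\{G_n>t\}|\,dt\la N^{1/3}\|b^n\|_1,
\]
and so $\lambda|\{\sum_nG_n>\lambda\}|\la N^{1/3}\|f\|_1$. The next lemma therefore completes the proof of Theorem \ref{t:quant}.

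\begin{lemma}
We have $\lambda\,|\{\sup_l|\sum_{j\ge l}w_j|>\lambda\}|\lc\|f\|_1$.
\end{lemma}

\begin{proof}
For a dyadic square $K$ of side $2^j$, $j\in\J_n$, let $w_K=T_j(b^n\chi_K\chi_{\{\tau_n<j\}})$. It is supported in $3K$. We claim that, for $\epsilon_K\in[-1,1]$,
\begin{equation}\label{e:bessel}
\Big\|\sum_K\epsilon_Kw_K\Big\|_2^2\lc N^{-2}\lambda\|f\|_1.
\end{equation}

Assume this for the moment and discard the squares with $w_K=0$. The remaining ones have total measure at most $2L\,2^{4L}\sum|Q|$. So, outside a set of measure $O(\|f\|_1/\lambda)$, each point lies in at most $2^{5L}$ of the squares $3K$. By the three lattice theorem \cite{LN}, the squares $3K$ fall into nine families, in each of which any two squares are nested or disjoint. Fix one family. Let $V_u$ be the sum of the $w_K$ for which $3K$ is contained in exactly $u$ members of the family. Outside the exceptional set, each sum of $w_K(x)$ over the members with $l(K)\ge2^l$ equals $\sum_{u\le v}V_u(x)$ for some $v\le2^{5L}$.

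The Rademacher--Menshov theorem (see \cite[Lemma 3.2]{Lai}) states that
\[
\Big\|\max_{v\le U}\Big|\sum_{u\le v}V_u\Big|\Big\|_2\lc\log(2+U)\max_\pm\Big\|\sum_{u\le U}\pm V_u\Big\|_2.
\]
With $U=2^{5L}$, the lemma follows from \eqref{e:bessel} and Chebyshev's inequality.

To prove \eqref{e:bessel}, let $u_j=\sum_{l(K)=2^j}\epsilon_Kw_K$. By Proposition \ref{p:crude}, $\sum_j\|u_j\|_2^2\lc N^{-3}\lambda\|f\|_1$. The function $u_j$ is an integral over $y$, with a weight bounded by $|b^n(y)|$, of functions $F$ obtained by restricting $\mathcal K_j(\cdot-y)$ to a set of lines through $y$. They satisfy $\int F=0$, $\|F\|_1\lc1$ and $\|F\|_\infty\lc2^{N-2j}$. Let $S_j$ be convolution with a standard mollifier supported in $\{|x|\le2^{j-L}\}$. If $F'$ is another such function, with parameters $y'$ and $j'\le j-2L$, then we assert that
\begin{equation}\label{e:fans}
|\inn{S_jF}{S_{j'}F'}|+|\inn{F-S_jF}{F'-S_{j'}F'}|\lc2^{-N-2j}\chi_{\{|y-y'|\le2^{j}\}}.
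\end{equation}

Indeed, $\|\nabla S_jF\|_\infty\lc2^{N+L-3j}$, so the pairings of $S_jF$ with the mean zero functions $F'$ and $S_{j'}F'$ are $O(2^{N-L-2j})$. It remains to bound $\inn F{F'-F'(\cdot-e)}$ for $|e|\le2^{j'-L}$. Only lines of $F$ with slopes $\theta$ in an interval of length $O(2^{j'-j})$ contribute. Let $\varepsilon=2^{-L/3}$. The part of $F'$ with slopes $\theta'$ within $\varepsilon$ of this interval has $L^1$ norm $O(2^N\varepsilon)$, and contributes $O(2^{2N-2j}\varepsilon)$. For the other slopes, the pairing of the two line measures is
\[
|\theta-\theta'|^{-1}k_{j,\theta}(r)k_{j',\theta'}(r'),\qquad\text{where }y+rv_\theta=y'+r'v_{\theta'}.
\]
Translation by $e$ changes $r$ and $r'$ by $O(|e|/\varepsilon)$, hence changes this expression by $O(\varepsilon2^{-j-j'})$. Integration against $|\om(\theta)\om(\theta')|$ gives $O(2^{N-2j}\varepsilon)$. Since $L\ge9N$, this proves \eqref{e:fans}.

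Now restrict $j$ to one residue class modulo $2L$ and expand $\|\sum S_ju_j\|_2^2$ and $\|\sum(u_j-S_ju_j)\|_2^2$. The squares $Q$ occurring in the $u_{j'}$ with $j'<j$ are disjoint and have side at most $2^j$. The corresponding $b_Q$ therefore have total mass $O(\lambda2^{2j})$ in any disc of radius $2^j$. By \eqref{e:fans},
\[
\Big\|\sum_ju_j\Big\|_2^2\lc\sum_j\|u_j\|_2^2+2^{-N}\lambda\|f\|_1
\]
within each class. The Cauchy--Schwarz inequality over the $2L$ classes gives \eqref{e:bessel}.
\end{proof}

\section{Proof of Propositions \ref{p:local} and \ref{p:crude}}\label{s:3}

We may assume that $f\ge0$. Throughout Sections \ref{s:3} and \ref{s:4}, $\kappa$ is a real Schwartz function on $\R$ with
\begin{equation}\label{e:kappa}
\operatorname{supp}\hat\kappa\subseteq[-1,1],\qquad\kappa(0)=0.
\end{equation}
Only the size of $\om$ is used, so every estimate for $\T$ also holds for $\T^+$.

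\subsection{A first stopping time}\label{s:stop}
Fix $\Lambda>0$ and integers $1\le J\le N$ and $\Gamma\ge0$. Put $D=\lceil N/J\rceil$ and $\W_0=\{[0,1)\}$. For $n\ge1$ let $\W_n$ be the family of maximal dyadic intervals $I\subseteq[0,1)$ with $5I\subseteq\{M\om>2^{nJ+2}\}$. Then $\W_D$ is empty, and each member of $\W_{n+1}$ lies in a member of $\W_n$. As for any Whitney decomposition, the intervals $3I$, $I\in\W_n$, have bounded overlap. Moreover
\begin{equation}\label{e:whit}
\sum_{I\in\W_n}|I|\le2^{-nJ},\qquad\int_I|\om|\lc2^{nJ}|I|\quad(I\in\W_n),
\end{equation}
and $|\om|\lc2^{nJ}$ almost everywhere outside $\bigcup\W_n$. Members of different families are regarded as distinct.

For $I\in\W_n$ and $l\in\Z$ put
\[
R_{I,l}=\{x:|x_1|\le2^l,\ |x_2-c_Ix_1|\le2^l|I|\},\qquad H_I=\frac{\Lambda}{2^{nJ}|I|}.
\]
Call a translate of $R_{I,l}$ \emph{heavy} if the mean of $f$ over it exceeds $H_I$. For fixed $I$ these parallelograms are images of squares under one linear map. By the Hardy--Littlewood theorem and \eqref{e:whit}, all heavy parallelograms lie in a set $E$ with
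\begin{equation}\label{e:E}
|E|\lc\sum_{n<D}\sum_{I\in\W_n}H_I^{-1}\|f\|_1\le N\Lambda^{-1}\|f\|_1.
\end{equation}
Let $\sigma(y,\theta)$ be the largest $l$ such that $y+R_{I,l}$ is heavy for some $I\ni\theta$, and $-\infty$ if there is none. Then
\begin{equation}\label{e:inE}
y+rv_\theta\in E\qquad\text{if }|r|\le2^j\text{ and }j\le\sigma(y,\theta).
\end{equation}

Say that $g$ is \emph{$l$-light} if $0\le g\le f\chi_{\{\sigma<l\}}$. In that case $g(\cdot,\theta)\le f_{I,l}$ for $\theta\in I$, where $f_{I,l}$ is the restriction of $f$ to the set of $y$ for which $y+R_{I,l}$ is not heavy. A translate of $\frac12R_{I,l}$ that contains such a $y$ lies in $y+R_{I,l}$. So $f_{I,l}$ has mean at most $4H_I$ over every translate of $\frac12R_{I,l}$. By averaging over translates,
\begin{equation}\label{e:light}
\int_Sf_{I,l}\lc H_I|S|\quad\text{if $S$ is convex and contains a translate of $\tfrac12R_{I,l}$.}
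\end{equation}

Let $\ell_n=\ell_n(\theta)$ be the length of the member of $\W_n$ containing $\theta$, or $0$ if there is none. Put $\ell_n'=\max(\ell_{n+1},2^{-\Gamma}\ell_n)$. Choose $\phi$ with $\hat\phi$ smooth, real, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\Phi_t$ be the operator with multiplier $\hat\phi(t\xi_2)$, so that $\Phi_0$ is the identity.

\begin{lemma}\label{l:between}
If $j\ge i$ and $g$ is $(i-\Gamma)$-light, then for each $n<D$
\[
\Big\|\int\om(\theta)\big(\Phi_{2^i\ell_{n+1}}-\Phi_{2^i\ell_n'}\big)(\kappa_j*_\theta g)\,d\theta\Big\|_2^2\lc2^{J-\Gamma}\Lambda\|f\|_1.
\]
\end{lemma}

The proof is given in Section \ref{s:4}.

\subsection{Proof of Proposition \ref{p:crude}}
Take $J=1$, $\Gamma=0$ and $\tau=\sigma$. The assertions involving $E$ follow from \eqref{e:E} and \eqref{e:inE}. Fix $\rho\ge0$ that satisfies \eqref{e:kappa} and is positive for $0<|r|\le1$. The function $g=f\chi_{\{\sigma<j\}}$ is $j$-light, and $T_j^+g\lc\T^+[\rho_j]g$. Since $\ell_n'=\ell_n$, summing Lemma \ref{l:between} over $n<N$ with $i=j$ gives
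\[
\|(\Phi_0-\Phi_{2^j})\T^+[\rho_j]g\|_2^2\lc N^2\Lambda\|f\|_1.
\]
The remaining function $\Phi_{2^j}\T^+[\rho_j]g$ has $L^1$ norm $O(\|f\|_1)$. It is bounded by $C\Lambda$, by \eqref{e:light} with $I=[0,1)$. \qed

\subsection{Passing to band-limited kernels}
We turn to Proposition \ref{p:local}. By dilation, assume that $\J=\{0,\dots,j_1\}$ with $j_1<2L$. It suffices to prove that, if $\kappa$ satisfies \eqref{e:kappa} and $\int\kappa=0$, then
\begin{equation}\label{e:model}
\|\mathcal Sf\|_{1,\infty}\la N^{1/3}\|f\|_1,\qquad
\mathcal Sf=\max_{l\in\J}\Big|\sum_{j=l}^{j_1}\T[\kappa_j](f\chi_{\{\tau<j\}})\Big|.
\end{equation}

To see this, first take $\kappa=\rho-\rho_1$ and $\tau=-\infty$. The sum telescopes, and we obtain the required bound for $\max_{j\in\J}\T^+[\rho_j]f$, and likewise for every translate of $\J$. Now $\gamma_j\lc\sum_{n\in\Z}2^{-|n|}\rho_{j+n}$ almost everywhere, and geometrically decaying series can be summed in weak $L^1$. So the bound holds for $\max_{j\in\J}\T^+[\gamma_j]f$, which dominates $\max_{j\in\J}T_j^+f$.

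Next take $\kappa(r)=(\zeta(r)-\zeta(2r))/r$, where $\zeta$ is an even real Schwartz function with $\zeta(0)=1$ and spectrum in $[-\frac12,\frac12]$. Telescoping gives $|\sum_{j=a}^b(k_{j,\theta}-\kappa_j)|\lc\gamma_a+\gamma_b$. We use this with $a=\max(l,\tau+1)$ and $b=j_1$. The first maximal function in Proposition \ref{p:local} is then at most
\[
\mathcal Sf+C\max_{j\in\J}\T^+[\gamma_j]f+C\sum_j\T^+[\gamma_j](f\chi_{\{\tau=j\}}),
\]
and the last term has $L^1$ norm $O(\|f\|_1)$.

To prove \eqref{e:model}, fix a set $A$ of finite positive measure and normalize $\|f\|_1=|A|$. It is enough to find $A'\subseteq A$ with
\begin{equation}\label{e:goal}
|A'|\ge|A|/2,\qquad\int_{A'}\mathcal Sf\la N^{1/3}|A|.
\end{equation}
We use Subsection \ref{s:stop} with
\[
J=\lceil N^{1/3}\rceil,\qquad\Gamma=2J,\qquad\Lambda=C_1N,
\]
where $C_1$ is so large that $|E|\le|A|/4$.

\subsection{A second stopping time}
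At each scale we spread the mass that has not yet stopped along its line, and stop as much of it as fits under the height $4$. Precisely, let $X_j=\{(y,\theta):j>\max(\tau,\sigma+\Gamma)\}$. Starting from $h_0=f$ and $Y_{-1}=0$, define for $j=0,\dots,j_1$
\begin{gather*}
a_j=\T^+[\nu_j](h_j\chi_{X_j}),\qquad c_j=\min\Big(1,\frac{4-Y_{j-1}}{a_j}\Big),\qquad Y_j=Y_{j-1}+c_ja_j,\\
g_j=h_j\chi_{X_j}\cdot(\nu_j*_\theta c_j),\qquad h_{j+1}=h_j-g_j,
\end{gather*}
with $c_j=1$ where $a_j=0$. All these functions are nonnegative. Also $Y_{j_1}\le4$, $\sum g_j\le f$, and $g_j$ is $(j-\Gamma)$-light.

By Fubini's theorem $\int c_ja_j=\int g_j\,d\mu$, so $\int Y_{j_1}\le|A|$. Hence
\[
A'=A\setminus(E\cup\{Y_{j_1}=4\})
\]
has measure at least $|A|/2$. On $A'$ every $c_j$ equals $1$, so
\begin{equation}\label{e:leak}
\int_{A'}\sum_ja_j\le|A|.
\end{equation}
The purpose of the construction is the following inequality. Suppose that $0\le m_i(y,\theta)\le B(y+rv_\theta)$ whenever $|r|\le2^i$. Then
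\begin{equation}\label{e:embed}
\sum_i\int m_ig_i\,d\mu\le\sum_i\int h_i\chi_{X_i}\,\nu_i*_\theta(c_iB)\,d\mu=\sum_i\int c_ia_iB\le4\int B.
\end{equation}

\subsection{Proof of Proposition \ref{p:local}}
We have $f\chi_{\{\tau<j\}}=h_j\chi_{\{\tau<j\}}+\sum_{i<j}g_i$. Consider the first term. Since $h_j=\sum_{i\ge j}g_i+h_{j_1+1}$ and $\sum_{j=a}^b|\kappa_j|\lc\sum_{j=a}^b\nu_j+\gamma_b$, its contribution to $\mathcal Sf$ is bounded by a constant times
\[
\sum_j\T^+[\nu_j](h_j\chi_{\{\tau<j\}})+\sum_i\T^+[\gamma_i]g_i+\T^+[\gamma_{j_1}]h_{j_1+1}.
\]
The last two terms have $L^1$ norm $O(|A|)$. In the first, the part with $j\le\sigma$ vanishes on $A'$ by \eqref{e:inE}. The part with $\sigma<j\le\sigma+\Gamma$ has $L^1$ norm at most $\Gamma|A|$. The rest is $\sum a_j$, to which \eqref{e:leak} applies. So the total contribution to the integral in \eqref{e:goal} is $O(J|A|)$.

For the second term put $Z_j=\sum_{i<j}\T[\kappa_j]g_i$. Every interval of integers in $\J$ is a disjoint union of dyadic blocks, at most two of each length. We bound the maximum over the blocks of one length by their square function and apply Khintchine's inequality. This gives
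\[
\int_A\max_l\Big|\sum_{j=l}^{j_1}Z_j\Big|\lc\log N\,\max_{\epsilon_j=\pm1}\int_A\Big|\sum_j\epsilon_jZ_j\Big|.
\]
Fix the signs and put $k_i=\sum_{i<j\le j_1}\epsilon_j\kappa_j$, so that $\sum\epsilon_jZ_j=\sum_i\T[k_i]g_i$. For each $i$ and $\theta$ decompose the identity as
\begin{equation}\label{e:id}
\Phi_0=\Phi_{2^{j_1}}+\sum_{n<D}Q_{i,n}^\theta+\sum_{n<D}\big(\Phi_{2^i\ell_{n+1}}-\Phi_{2^i\ell_n'}\big).
\end{equation}
Here the \emph{windows} are $Q_{i,0}^\theta=\Phi_{2^i\ell_0'}-\Phi_{2^{j_1}}$ and $Q_{i,n}^\theta=\Phi_{2^i\ell_n'}-\Phi_{2^i\ell_n}$ for $n\ge1$. By Lemma \ref{l:between}, applied to each of the $O(N^3)$ triples $(i,j,n)$, the last sum in \eqref{e:id} contributes at most $CN^3(2^{-J}N)^{1/2}|A|\lc|A|$. The other terms are covered by the next lemma.

\begin{lemma}\label{l:window}
With the notation above,
\[
\int_A\Big|\sum_i\int\om(\theta)\Big(\Phi_{2^{j_1}}+\sum_{n<D}Q_{i,n}^\theta\Big)(k_i*_\theta g_i)\,d\theta\Big|\la D^{1/2}|A|.
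\]
\end{lemma}

Since $J+D^{1/2}\lc N^{1/3}$, we obtain \eqref{e:goal}. \qed

\section{Proof of Lemmas \ref{l:between} and \ref{l:window}}\label{s:4}

\subsection{Proof of Lemma \ref{l:between}}
Fix $I\in\W_n$ and put $s=2^{i-\Gamma}|I|$. Only the $\theta\in I$ with $2^i\ell_{n+1}(\theta)<s$ contribute, and all integrals in $\theta$ below are restricted to them. For such $\theta$ we have $2^i\ell_n'=s$. Partition $I$ into intervals $V$ of length $2^{-j}s$, and let $F_V$ be the part of the integral in the lemma that comes from $V$.

The integrand has spectrum in $\{|\xi_2|\ge1/s,\ |\xi_1+\theta\xi_2|\le2^{-j}\}$. Thus $-\xi_1/\xi_2\in3V\subseteq3I$ on the spectrum of $F_V$. These sectors have bounded overlap as $I$ and $V$ vary. In view of \eqref{e:whit}, it suffices to show that
\begin{equation}\label{e:sector}
\sum_{V\subseteq I}\|F_V\|_2^2\lc2^{J-\Gamma}\Lambda\,2^{nJ}|I|\,\|f\|_1.
\end{equation}

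We may now estimate the two operators $\Phi_t$ separately, with $t=t(\theta)$ equal to $2^i\ell_{n+1}$ or to $s$. In both cases $2^i\ell_{n+1}\le t\le s$. The corresponding part of $F_V$ is bounded by $G_V*f_{I,i-\Gamma}$, where
\[
G_V(x)=|\kappa_j(x_1)|\int_V|\om(\theta)|\,|\phi|^{(t)}(x_2-\theta x_1)\,d\theta.
\]
Let $U_V(x)=(1+2^{-j}|x_1|+s^{-1}|x_2-c_Vx_1|)^2$. The parallelogram $\{|x_1|\le2^j,\ |x_2-c_Vx_1|\le s\}$ contains $\frac12R_{I,i-\Gamma}$. So \eqref{e:light} gives $U_V^{-2}*f_{I,i-\Gamma}\lc2^jsH_I$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{e:GV}
\|G_V*f_{I,i-\Gamma}\|_2^2\lc2^jsH_I\,\|U_VG_V\|_2^2\,\|f\|_1.
\end{equation}
For $\theta\in V$ we have $U_V(x)\lc(1+2^{-j}|x_1|)^2(1+|x_2-\theta x_1|/s)^2$. Therefore, with $\beta(r)=(1+|r|)^2|\kappa(r)|$,
\[
\sum_VU_VG_V(r,x_2)\lc\beta_j(r)\,G^r(x_2),\qquad G^r(x_2)=\int_I|\om(\theta)|\gamma^{(t)}(x_2-r\theta)\,d\theta.
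\]

We estimate $G^r$ by duality. Let $u\ge0$, $\|u\|_{L^2(\R)}=1$, and put $m=\min(|r|,2^i)$. Suppose that $\theta\in I'\in\W_{n+1}$. Then $r\theta$ lies in a subinterval of $I'_r=\{r\theta':\theta'\in I'\}$ of length $m|I'|\le t$, and so
\[
(\gamma^{(t)}*u)(r\theta)^2\lc\frac1{m|I'|}\int_{I'_r}(Mu)^2.
\]
For almost every other $\theta$ we have $(\gamma^{(t)}*u)(r\theta)\lc Mu(r\theta)$ and $|\om(\theta)|\lc2^{(n+1)J}$. With \eqref{e:whit}, these bounds give
\[
\int_I|\om(\theta)|(\gamma^{(t)}*u)(r\theta)^2\,d\theta\lc2^{(n+1)J}/m.
\]
By the Cauchy--Schwarz inequality and \eqref{e:whit} again, $\|G^r\|_2^2\lc2^{(2n+1)J}|I|/m$. Since $\kappa(0)=0$ and $j\ge i$, we conclude that
\[
\sum_V\|U_VG_V\|_2^2\lc2^{(2n+1)J}|I|\int\frac{\beta_j(r)^2}{\min(|r|,2^i)}\,dr\lc2^{(2n+1)J}|I|\,2^{-i-j}.
\]
Together with \eqref{e:GV} this is \eqref{e:sector}. \qed

\subsection{Two preliminary lemmas}
Fix an even Schwartz function $\eta$ with $\hat\eta(\xi)=\xi/\sin\xi$ on $[-2,2]$. Then convolution with $\nu^{(t)}*\eta^{(t)}$ is the identity on functions with spectrum in $[-2/t,2/t]$. Put $\check k_i(r)=k_i(-r)$ and $\tilde k_i=\eta_i*\check k_i$, so that $\check k_i=\nu_i*\tilde k_i$. Define
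\[
\B\psi(x)=\sup\big\{|\tilde k_i*_\theta\psi(x+rv_\theta)|:\ i\in\J,\ \theta\in[0,1),\ |r|\le2^{i+1}\big\}.
\]

\begin{lemma}\label{l:annulus}
If the spectrum of $\psi$ lies in $\{t/2\le|\xi_2|\le2t\}$ for some $t>0$, or in $\{|\xi_2|\le2^{1-j_1}\}$, then $\|\B\psi\|_{2,\infty}\lc\|\psi\|_2$.
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 1.1]{BDPR}, which for $m=\operatorname{sgn}$ is due to Lacey and Li \cite{LL}. Suppose that $|\partial^lm(\xi)|\lc|\xi|^{-l}$ on $\R\setminus\{0\}$ for $l$ up to a certain absolute order, and that $\psi$ has spectrum in $\{1/2\le|\xi|\le3\}$. Then
\begin{equation}\label{e:LL}
\Big\|\sup_{e\in S^1}\Big|\int m(\xi\cdot e)\hat\psi(\xi)e^{ix\cdot\xi}\,d\xi\Big|\Big\|_{2,\infty}\lc\|\psi\|_2.
\end{equation}

Consider the first case of the lemma. Let $k$ be either $\check k_{-1}$ or $\mathrm{p.v.}\,1/r$. Since $\int\kappa=0$, the multiplier $m=\hat k$ is admissible in \eqref{e:LL}. Put $\mathcal C\psi=\sup_{\theta\in\R}|k*_\theta\psi|$. We claim that
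\begin{equation}\label{e:C}
\|\mathcal C\psi\|_{2,\infty}\lc\|\psi\|_2,\qquad|(k\,\zeta(2^{-j}\cdot))*_\theta\psi|\lc M_2\mathcal C\psi,
\end{equation}
uniformly in $j$, in $\theta\in\R$, and in $\zeta$ from a bounded set of Schwartz functions.

A dilation in $x_2$ only reparametrizes $\theta$, so we may take $t=1$. By density, let $\hat\psi$ be smooth with compact support. Apply \eqref{e:LL} to $\psi(\varepsilon x_1,x_2)$, with the multiplier $m(\cdot/\varepsilon)$ and $e=v_{\varepsilon\theta}/|v_{\varepsilon\theta}|$. After rescaling, this bounds the supremum over $\theta$ of the multipliers $m((\xi_1+\theta\xi_2)/|v_{\varepsilon\theta}|)$ applied to $\psi$. Letting $\varepsilon\to0$ and using Fatou's lemma gives the first claim. The multiplier in the second claim is
\[
\frac1{2\pi}\int2^j|\xi_2|\,\hat\zeta(2^j\vartheta\xi_2)\,m(\xi_1+(\theta-\vartheta)\xi_2)\,d\vartheta.
\]
After a smooth cutoff to $|\xi_2|\approx1$, the factor in front of $m$ has a kernel in $x_2$ bounded by $C2^j\gamma(2^j\vartheta)\gamma(x_2)$. This proves the second claim.

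Call $\beta_j$ a \emph{bump at scale $j$} if $\beta$ lies in a bounded set of Schwartz functions. Taking $k=\mathrm{p.v.}\,1/r$ and $\zeta(r)=r\beta(r)$, we see that \eqref{e:C} controls all bumps. If $\zeta\in C_c^\infty$ equals $1$ near $0$, then $\check k_i$ differs from $\check k_{-1}(1-\zeta(2^{-i}\cdot))$ by a bump at scale $i$. Moreover, since $\int\eta=1$, for $|r|\le2^{i+1}$ the difference $\tilde k_i(\cdot+r)-\check k_i$ is a sum over $j>i$ of $2^{i-j}$ times a bump at scale $j$. So $\B\psi$ is controlled by the two functions $M_2\mathcal C\psi$, and $M_2$ is bounded on $L^{2,\infty}$.

In the second case, multiply $\psi$ by $e^{itx_2}$ with $t=2^{2-j_1}$. This brings us to the first case, with the kernels on lines multiplied by $r\mapsto e^{it\theta r}$. That changes them by a sum over $j\le j_1$ of $2^{j-j_1}$ times a bump at scale $j$, which is again controlled by \eqref{e:C}.
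\end{proof}

\begin{lemma}\label{l:entropy}
Let $u\in L^1(\R)$, $0\le u\le H$, and let $H_0>0$. Let $\Psi=\sum_w\Psi_w$ be a finite sum of $L^2$ functions, where $\Psi_w$ has spectrum in $\{2^{-w-1}\le|\xi|\le2^{-w+1}\}$. Then
\[
\Big|\int u\Psi\Big|^2\lc\log\Big(2+\frac H{H_0}\Big)\int u\cdot\Big(\sum_w\int u\,M(|\Psi_w|^2)+H_0\int|\Psi|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $u^t$ and $\Psi^t$ be the heat extensions, so that $\int u\Psi=2\int_0^\infty\!\int\partial u^t\,\partial\Psi^t\,dx\,dt$. The function $F(u)=(u+H_0)\log(1+u/H_0)-u$ satisfies $F''(u)=1/(u+H_0)$ and $0\le F(u)\le u\log(1+u/H_0)$. Differentiating $\int F(u^t)$ in $t$ gives
\[
\int_0^\infty\!\!\int\frac{|\partial u^t|^2}{u^t+H_0}\le\int F(u)\le\log\Big(1+\frac H{H_0}\Big)\int u.
\]
By the Cauchy--Schwarz inequality it remains to estimate $\iint(u^t+H_0)|\partial\Psi^t|^2$. The term with $H_0$ equals $\frac12H_0\|\Psi\|_2^2$. For the other, put $a(t)=t^{1/2}(1+t)^{-2}$. Then
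\[
|\partial\Psi_w^t|\lc t^{-1/2}a(4^{-w}t)\,\gamma_w*|\Psi_w|,\qquad\text{so}\qquad
|\partial\Psi^t|^2\lc t^{-1}\sum_wa(4^{-w}t)\,\gamma_w*|\Psi_w|^2.
\]
The convolution of $\gamma_w$ with the heat kernel is even and decreasing in $|x|$. Hence $\int u^t\,\gamma_w*|\Psi_w|^2\lc\int u\,M(|\Psi_w|^2)$. Integration in $t$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{l:window}}
We pair the function in the lemma with a function $\psi$ satisfying $|\psi|\le\chi_A$. Let $\psi_w=(\Phi_{2^w}-\Phi_{2^{w+1}})\psi$ for $w<j_1$, and $\psi_{j_1}=\Phi_{2^{j_1}}\psi$. Put $p=2+1/\log N$. We have $\|\B\psi_w\|_\infty\lc N$, so Lemma \ref{l:annulus} gives
\begin{equation}\label{e:Lp}
\sum_{w\le j_1}\|\B\psi_w\|_p^p\lc\frac{N^{p-2}}{p-2}\sum_{w\le j_1}\|\psi_w\|_2^2\la|A|.
\end{equation}

For $|r|\le2^i$ we have $|\check k_i*_\theta\psi_{j_1}(y)|\le\B\psi_{j_1}(y+rv_\theta)$. By H\"older's inequality, \eqref{e:embed} and \eqref{e:Lp}, the term with $\Phi_{2^{j_1}}$ contributes at most $C|A|^{1-1/p}\|\B\psi_{j_1}\|_p\la|A|$.

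For the windows, fix $i$, $n$ and $\theta\in I\in\W_n$, and put $s=2^i\ell_n'$. We have $Q_{i,n}^\theta\psi=\sum_{w\in W}\psi_w$, where $W=W(i,n,\theta)$ is a set of integers with $2^w\ge s$. For fixed $i$ and $\theta$ these sets are disjoint, and together they have at most $D\Gamma+j_1\lc N$ elements. Writing $*_2$ for convolution in $x_2$, put
\[
u=\nu^{(s)}*_2(\nu_i*_\theta g_i),\qquad\Psi_w=\eta^{(s)}*_2(\tilde k_i*_\theta\psi_w),\qquad\Psi=\sum_{w\in W}\Psi_w.
\]
Then $\inn{Q_{i,n}^\theta(k_i*_\theta g_i)}\psi=\inn u\Psi$. Each value of $u$ is a mean of $g_i(\cdot,\theta)$ over a translate of $\{|x_1|\le2^i,\ |x_2-\theta x_1|\le s\}$. This parallelogram contains $\frac12R_{I,i-\Gamma}$, so $u\lc H_I$ by \eqref{e:light}.

Apply Lemma \ref{l:entropy} on each vertical line with $H_0=N^{-3}H_I$. Then use the Cauchy--Schwarz inequality in $x_1$, $\theta$, $i$ and $n$. Since $\sum_{i,n}\int|\om|\,\|u\|_1\,d\theta\le D|A|$, we get
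\[
\sum_{i,n}\int|\om(\theta)|\,|\inn u\Psi|\,d\theta\la(D|A|)^{1/2}(\Sigma_1+\Sigma_2)^{1/2},
\]
where
\[
\Sigma_1=\sum_{i,n}\int|\om|\sum_{w\in W}\inn u{M_2|\Psi_w|^2}\,d\theta,\qquad
\Sigma_2=N^{-3}\sum_{i,n}\sum_{I\in\W_n}H_I\int_I|\om|\,\|\Psi\|_2^2\,d\theta.
\]
It remains to show that $\Sigma_1+\Sigma_2\la|A|$.

\medskip
\textbf{Estimate of $\Sigma_1$.} Write $\inn u{M_2|\Psi_w|^2}=\int g_i(y,\theta)m_{i,w}(y,\theta)\,dy$, where
\[
m_{i,w}=\nu_i*_\theta\big(\nu^{(s)}*_2M_2|\Psi_w|^2\big).
\]
Set $m_{i,w}=0$ if $w$ lies in none of the sets $W(i,n,\theta)$. By the definition of $\B$,
\[
m_{i,w}(y,\theta)\lc B_w(y+rv_\theta)\quad(|r|\le2^i),\qquad B_w=M_2M_2\big[(M_2\B\psi_w)^2\big].
\]
The norm of $M_2$ on $L^{p/2}$ is $O(\log N)$, so $\sum_w\int B_w^{p/2}\la|A|$ by \eqref{e:Lp}. Now H\"older's inequality and \eqref{e:embed} give
\[
\Sigma_1\lc(N|A|)^{1-2/p}\Big(\sum_w\sum_i\int m_{i,w}^{p/2}g_i\,d\mu\Big)^{2/p}\la|A|.
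\]

\medskip
\textbf{Estimate of $\Sigma_2$.} We have $|\hat\Psi|\lc|\hat\psi|$ and $H_I\int_I|\om|\lc\Lambda$. If $n\ge1$, then $|\xi_2|\ge2^{-i}/|I|$ and $|\xi_1+\theta\xi_2|\le2^{-i}$ on the spectrum of $\Psi$, so $-\xi_1/\xi_2\in3I$ there. These sectors have bounded overlap for $I\in\W_n$, while $\W_0$ has only one member. There are $O(N^2)$ pairs $(i,n)$, so
\[
\Sigma_2\lc N^{-3}N^2\Lambda\|\psi\|_2^2\lc|A|.
\]
This proves Lemma \ref{l:window}, and with it Theorem \ref{t:main}. \qed

\section{Proof of Theorem \ref{t:counter}}\label{s:5}

For every large power of two $K$ we construct an odd $\Om$ with $\|\Om\|_1\lc1$ and $\log\|\Om\|_\infty\lc K^2\log K$, and a truncation $T$ of its singular integral to an annulus, such that
\begin{equation}\label{e:lower}
\|T\|_{L^1\to L^{1,\infty}}\gtrsim K^{1/2-1/q}.
\end{equation}
This implies the theorem. Suppose that $T_{\Om,*}$ were of weak type $(1,1)$ for all odd $\Om\in L(\log L)^\alpha$. The supremum of the weak type constants of the annular truncations would then be a finite, lower semicontinuous, homogeneous and quasi-subadditive function on this Banach space. By Baire's theorem it would be bounded by a multiple of the norm. But our kernels have norm $O((K^2\log K)^\alpha)$, and $2\alpha<\frac12-\frac1q$.

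The idea is to make $Tf$ behave like a sum of $K$ independent signs on a set of density about $K^{-1/q}$. In this section subscripts are ordinary indices, not dilations.

\subsection{A binary code}
Let $m=2^q-1\le d-1$. Identify $\mathbb F_2^m$ with $\mathbb F_2[X]/(X^m-1)$, and let $P$ be multiplication by $X+X^2+X^4+\dots+X^{2^{q-1}}$. Then $P^2=P\ne0$. Let $\A$ be the range of $P$, also regarded as a subset of $\{0,1\}^m$, and let $p=\#\A$. Since $\A$ is invariant under cyclic shifts, it contains a vector $b$ with $b_1=1$. Let $D_S$ be the projection onto a set $S$ of coordinates.

\begin{lemma}\label{l:code}
If $\#S<q$, then $I+PD_S$ is invertible.
\end{lemma}

\begin{proof}
We show that $(PD_S)^q=0$. Otherwise there is a sequence of $q$ elements of $S$ whose consecutive differences are powers of two modulo $m$. Two of its terms coincide, so a nonempty sum of fewer than $q$ powers of two is divisible by $m$. Merging equal terms, with exponents taken modulo $q$, we obtain such a sum with distinct terms from $\{1,2,\dots,2^{q-1}\}$. That sum lies strictly between $0$ and $m$, a contradiction.
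\end{proof}

\subsection{The kernel and the test function}
Put
\[
G=K^2,\quad\ell_k=G^{2(K+1-k)},\quad\rho_k=\ell_k/G,\quad R=\ell_0,\quad\delta_k=R^{-2k}\qquad(0\le k\le K+1).
\]
For $a=(a^1,\dots,a^K)\in\A^K$ let $\theta_a=\sum_k\delta_ka^k\in\R^m\subseteq\R^{d-1}$. Define the odd function $\Om$ by requiring that $\Om(1,\theta)|(1,\theta)|^{-d}$ be the probability density of $\theta_a+\vartheta$. Here $a$ is uniform in $\A^K$ and $\vartheta$ is uniform in the ball of radius $\delta_{K+1}$ in $\R^{d-1}$. This $\Om$ has the stated size. Let $T$ be the truncation to $\frac12<|x|<\rho_0$.

Let $c:\Z\to\A$ be a $p$-periodic enumeration of $\A$, and put $c^k(s)=c(\lfloor s/(2\ell_k)\rfloor)$. For $s\in2\Z$ and $u\in\R^m$ let $F_k(s,u)=p$ if
\begin{equation}\label{e:Fk}
P\lfloor u\rfloor+\lfloor u_1/\ell_k\rfloor b=c^k(s)\quad\text{in }\mathbb F_2^m,
\end{equation}
and $F_k(s,u)=0$ otherwise. In $u$ this function is $2\ell_k\Z^m$-periodic and has mean $1$. Put $f_s(u)=\prod_{k=1}^KF_k(s,u/\delta_k)$. The factors depend on disjoint groups of binary digits of $u$, so $f_s$ is a $\Z^m$-periodic function of mean $1$.

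Denote the first $1+m$ coordinates of $\R^d$ by $(t,u)$; nothing will depend on the others. Let $f$ be the periodic measure with density $f_s$ on each hyperplane $t=s$, $s\in2\Z$. We shall show that $|Tf|\gtrsim K^{1/2}$ on a set of density $\gtrsim K^{-1/q}$. The kernel of $T$ is bounded and compactly supported, so \eqref{e:lower} then follows by restricting $f$ to a large cube and mollifying.

\subsection{Evaluation of $Tf$}
Let $\varepsilon=c_2K^{-1/q}$, with a small $c_2$ to be chosen. Consider points
\[
t=s_0+1+\eta,\qquad u=y+(1+\eta)\theta_a,
\]
where $s_0\in2\Z$, $0\le\eta\le\varepsilon$, $a\in\A^K$ and $f_{s_0}(y)\ne0$. At such a point $Tf$ is the average over $\vartheta$ of
\[
\sum_{s\in2\Z,\ |t-s|<\rho_0}\frac{Y(s)}{t-s},\qquad Y(s)=p^{-K}\sum_{\bar a\in\A^K}f_s\big(u-(t-s)(\theta_{\bar a}+\vartheta)\big).
\]
Write $y/\delta_k=z+\phi$, with $z\in\Z^m$ and $\phi\in[0,1)^m$. Call the level $k$ \emph{regular} if
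\begin{itemize}
\item[(i)] each $\phi_i$ is at distance more than $1/G$ from $0,\eta,1-\eta,1$, and fewer than $q$ of the $\phi_i$ lie outside $[\varepsilon,1-\varepsilon]$;
\item[(ii)] $\dist(y_1/\delta_k,\ell_k\Z)>2\rho_k$ and $\dist(s_0,2\ell_k\Z)>2\rho_k$.
\end{itemize}
Assume in this subsection that all levels are regular.

Suppose that $\bar a^i=a^i$ for $i<k$. Modulo $2\ell_k\Z^m$, the argument of $F_k$ in $Y(s)$ is
\[
z+\phi+(1+\eta)(a^k-\bar a^k)+(s-s_0)\bar a^k+O(1/R).
\]
By (i) its integer part is $z'=z+(I+D_S)(a^k-\bar a^k)+(s-s_0)\bar a^k$, where
\[
S=\{i:a_i^k=1,\ \phi_i>1-\eta\}\cup\{i:a^k_i=0,\ \phi_i<\eta\},\qquad\#S<q.
\]
Since $F_k(s_0,y/\delta_k)\ne0$, the $k$th factor is nonzero exactly when
\begin{equation}\label{e:solve}
(I+PD_S)(a^k+\bar a^k)=\big(\lfloor z_1'/\ell_k\rfloor+\lfloor z_1/\ell_k\rfloor\big)b+c^k(s)+c^k(s_0).
\end{equation}
Let $n_k(s)$ be the number of solutions $\bar a^k\in\A$.

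If $|t-s|<\rho_k$, then the right side of \eqref{e:solve} vanishes by (ii), and Lemma \ref{l:code} shows that $\bar a^k=a^k$ is the only solution. Consequently, for $|t-s|<\rho_K$ only $\bar a=a$ contributes, and $Y(s)=1$. Similarly, on
\[
\mathcal R_k=\{s\in2\Z:\rho_k<|t-s|<\rho_{k-1}\}
\]
only the $\bar a$ with $\bar a^i=a^i$ for $i<k$ contribute. There $Y(s)$ is the average over $\bar a^k,\dots,\bar a^K$ of $F_k\Pi_{k+1}$, where $\Pi_i$ denotes the product of the factors with indices $i,\dots,K$.

We next show that $\Pi_{k+1}$ averages out in $s$. For fixed $\bar a$ and $\vartheta$, and any interval $\J$ of even integers in $\{|t-s|<\rho_0\}$, we claim that
\begin{equation}\label{e:disc}
\Big|\sum_{s\in\J}(\Pi_i-1)\Big|\lc\ell_i+KG^{-2}\#\J.
\end{equation}
Modulo periods, the argument of $F_i$ is a constant plus $s\bar a^i$, plus a linear drift of total size less than $1$. So on each of $O(1)$ intervals of $s$, the left side of \eqref{e:Fk} agrees with a $2\ell_i$-periodic $\A$-valued function. On each of them, $F_i$ agrees with a $2p\ell_i$-periodic function with mean $1$ and $O(1)$ jumps per period. Thus, for a constant $C_2$, we have $|\sum_\J(F_i-1)|\le C_2\ell_i$, and $\{s\in\J:F_i=p\}$ is a union of at most $C_2(1+\#\J/\ell_i)$ intervals.

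Suppose that the sums for $\Pi_{i+1}$ are bounded by $2C_2\ell_{i+1}+\beta\#\J$, with $\beta\le\frac12$. From $\Pi_i-1=(F_i-1)+F_i(\Pi_{i+1}-1)$, those for $\Pi_i$ are bounded by
\begin{multline*}
C_2\ell_i+2pC_2^2\ell_{i+1}(1+\#\J/\ell_i)+\beta(\#\J+C_2\ell_i)\\
\le2C_2\ell_i+(\beta+2pC_2^2G^{-2})\#\J.
\end{multline*}
Downward induction from $\Pi_{K+1}=1$ proves \eqref{e:disc}.

Now sum by parts on each interval in $\mathcal R_k$ on which $F_k$ is constant. By \eqref{e:disc}, replacing $\Pi_{k+1}$ by $1$ causes an error of at most
\[
C\ell_{k+1}\big(\rho_k^{-1}+\ell_k^{-1}\log G\big)+CKG^{-2}\log G\lc1/G.
\]
Since $\sum_{|t-s|<\rho_0}(t-s)^{-1}=O(1)$, we conclude that
\begin{equation}\label{e:sum}
Tf(t,u)=\sum_{k=1}^KZ_k+O(1),\qquad Z_k=\sum_{s\in\mathcal R_k}\frac{n_k(s)-1}{t-s}.
\end{equation}
For fixed $t$ and $y$, the term $Z_k$ depends only on $a^k$.

\subsection{Proof of \eqref{e:lower}}
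Let $U$ be the fractional part of $y_1/(\delta_k\ell_k)$. Call the level $k$ \emph{favorable} if
\[
\phi\in[\tfrac14,\tfrac34]^m,\qquad\dist(s_0,2\ell_k\Z)\ge\ell_k/2,\qquad U\le c_0.
\]
For a regular favorable level, $S$ is empty and \eqref{e:solve} becomes
\[
\bar a^k+\bar a^k_1\,e(s)\,b=a^k+c^k(s)+c^k(s_0).
\]
Here $e(s)\in\{0,1\}$ is the parity of $\lfloor(z_1+a_1^k-1+s-s_0)/\ell_k\rfloor+\lfloor z_1/\ell_k\rfloor$. The map $v\mapsto v+v_1b$ is two-to-one from $\A$ onto $\{v\in\A:v_1=0\}$. Hence
\[
n_k(s)-1=(-1)^{a_1^k}\,e(s)\,(-1)^{c_1^k(s)+c_1^k(s_0)}.
\]
The dependence of $e$ on $a_1^k$ affects only $O(1)$ values of $s$ in each interval of length $\ell_k$. So $Z_k=(-1)^{a_1^k}\zeta_k+O(1/G)$, with $\zeta_k$ independent of $a$.

The function $n_k-1$ is bounded and $2p\ell_k$-periodic, so the terms with $|t-s|\ge\ell_k/4$ contribute $O(1)$ to $\zeta_k$. (Its mean cancels by symmetry, and the rest is summed by parts.) In the remaining range $c^k(s)=c^k(s_0)$, and $e(s)=1$ exactly when $t-s>U\ell_k+O(1)$. Therefore $\zeta_k=\frac12\log(1/U)+O(1)$. We fix $c_0$ so small that $\zeta_k\ge1$.

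Fix $\eta$. Choose $s_0$ uniformly from a period, then $y\in[0,1)^m$ with density $f_{s_0}$, and $a$ uniformly. For each $k$, the first $\log_2R$ binary digits of the $\phi_i$ and the residue of $\lfloor z_1/2\rfloor$ modulo $\ell_k$ are uniform and independent. So each level is favorable with probability at least some $c_1>0$, and fails to be regular with probability $O(\varepsilon^q+1/G)$. Take $c_2$ small and $K$ large. Then, with probability at least $c_1/4$, all levels are regular and at least $c_1K/2$ of them are favorable.

Fix such $s_0$ and $y$, and fix $a^k$ at the unfavorable levels. The remaining signs $(-1)^{a_1^k}$ are independent and symmetric. By Erd\H os's theorem \cite{Erd}, a sum of $n$ such signs with coefficients at least $1$ falls in a given unit interval with probability $O(n^{-1/2})$. In view of \eqref{e:sum}, we get $|Tf(t,u)|\gtrsim K^{1/2}$ with probability $\gtrsim1$.

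Finally, for fixed $t$ and $a$, the measure $p^{-K}f_{s_0}(y)\,dy$ is Lebesgue measure on $\{f_{s_0}\ne0\}$. The translations $y\mapsto y+(1+\eta)\theta_a$, restricted to the $y$ in this set with all levels regular, have disjoint ranges modulo $\Z^m$. This is because only $\bar a=a$ contributes to $Y(s_0)$ when $\vartheta=0$. So the probability just obtained is a lower bound for the density of $\{|Tf|\gtrsim K^{1/2}\}$ on the hyperplanes $t\in2\Z+1+\eta$. Integrating over $0\le\eta\le\varepsilon$ gives a set of density $\gtrsim K^{-1/q}$, which proves \eqref{e:lower}. \qed

\end{document}
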